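\documentclass{article}
\usepackage{amsmath, amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\Todorcevic{Todor\v{c}evi\'{c}}
\def\Velickovic{Veli\v{c}kovi\'{c}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\supp}{supp}
\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}

\title{An \(\omega_2\)-Souslin Tree from CH and \(\Box_{\omega_1}\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove that CH and \(\Box_{\omega_1}\) imply the existence of an \(\omega_2\)-Souslin tree, which can be taken to be either coherent or countably closed. No diamond principle and no assumption on \(2^{\omega_1}\) is needed. Hence, if CH holds and there are no \(\omega_2\)-Souslin trees, then \(\omega_2\) is a Mahlo cardinal in \(L\). This improves the lower bound obtained by Shelah and Stanley~\cite{SSforcing} in 1982.
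\end{abstract}

\section{Introduction}
The first test for a generalization of Martin's Axiom to \(\omega_2\) is whether it eliminates the \(\omega_2\)-Souslin trees. The axioms of Baumgartner~\cite{Baumgartner} and Shelah~\cite{ShelahMA} are formulated under CH and \(2^{\omega_1}>\omega_2\). In this cardinal arithmetic the trees can indeed be eliminated, at the price of a large cardinal.

\begin{theorem}[Laver--Shelah~\cite{LS}]\label{LaverShelah}
If there is a weakly compact cardinal, then there is a forcing extension in which CH holds and there are no \(\omega_2\)-Souslin trees.
\end{theorem}

Here an \textit{\(\omega_2\)-Souslin tree} is a tree of height \(\omega_2\) with no chains and no antichains of cardinality \(\omega_2\). Some large cardinal is necessary.

\begin{theorem}[Shelah--Stanley~\cite{SSforcing}]\label{Inaccessible}
If CH holds and there are no \(\omega_2\)-Souslin trees, then \(\omega_2\) is inaccessible in \(L\).
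\end{theorem}

The recurring obstacle for forcing axioms at this level is Jensen's principle \(\Box_{\omega_1}\). Shelah and Stanley~\cite{SSmartin} showed that it follows from Shelah's axiom, and that together with Baumgartner's axiom it produces an \(\omega_2\)-Souslin tree. \Todorcevic{} and Xiong~\cite{TX} refuted the forcing axiom for countably compact, \(\omega_2\)-Knaster, well-met posets by deriving \(\Box_{\omega_1}\) from it: the square sequence yields a nonspecial tree which the axiom would have to specialize. This raises the question whether CH and \(\Box_{\omega_1}\), with no further help, already give a Souslin tree.

The constructions of Jensen~\cite{Jensen}, Gregory~\cite{Gregory} and Rinot~\cite{Rinot} do not answer it. They guess subsets of \(\omega_2\), and their hypotheses imply \(2^{\omega_1}=\omega_2\). The closest earlier result moves the guessing one cardinal down.

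\begin{theorem}[Lambie-Hanson--Rinot~\cite{LHR}]\label{LHRTheorem}
If \(\kappa\) is an infinite cardinal and \(\diamondsuit(\kappa^+)\) and \(\Box_{\kappa^+}\) hold, then there is a \(\kappa^{++}\)-Souslin tree.
\end{theorem}

For uncountable \(\kappa\), Shelah~\cite{ShelahDiamonds} proved that \(\diamondsuit(\kappa^+)\) is equivalent to \(2^\kappa=\kappa^+\). For \(\kappa=\omega\) this equivalence is false, by Jensen's model of CH without \(\omega_1\)-Souslin trees~\cite{DJ}. So Theorem~\ref{LHRTheorem} leaves out exactly the case of Theorems~\ref{LaverShelah} and~\ref{Inaccessible}. We settle that case.

A downward closed tree \(T\subseteq 2^{<\omega_2}\) is \textit{uniformly coherent} if any two nodes of the same height differ in only finitely many places and \(T\) is closed under finite changes. It is \textit{countably compact} if the union of every countable chain in \(T\) belongs to \(T\).

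\begin{theorem}\label{Main}
Assume CH and \(\Box_{\omega_1}\). Then there is a uniformly coherent \(\omega_2\)-Souslin tree, and there is a countably compact \(\omega_2\)-Souslin tree.
\end{theorem}

By Jensen~\cite{Jensen}, \(\Box_{\omega_1}\) holds unless \(\omega_2\) is Mahlo in \(L\). We therefore obtain the following improvement of Theorem~\ref{Inaccessible}.

\begin{theorem}\label{Mahlo}
If CH holds and there are no \(\omega_2\)-Souslin trees, then \(\omega_2\) is Mahlo in \(L\).
\end{theorem}

We build countably many trees \(T_n\) and show that they cannot all have large antichains. The idea of comparing \(\omega\)-sequences of nodes in this way comes from the super-Souslin trees of~\cite{SSforcing}, and it is also used in~\cite{LHR}. The trees are defined by \Todorcevic's walks on ordinals~\cite{Walks}, and they resemble the trees that one gets by composing a characteristic of walks with a Cohen generic function. The new point is that nothing has to be guessed. Each step of a walk carries one of \(\omega_1\) labels, and each label has countably many possible values. We show that two sequences of nodes can be matched by prescribing the values of finitely many labels. Since a product of \(\omega_1\) countable discrete spaces is separable, countably many assignments of values realize all such prescriptions, and \(T_n\) is built from the \(n\)-th assignment.

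\section{Weighted Walks Along a \(\Box_{\omega_1}\)-Sequence}
From now on we assume CH and fix a \(\Box_{\omega_1}\)-sequence. Thus, for every limit ordinal \(0<\beta<\omega_2\), the set \(C_\beta\) is a club in \(\beta\) of order type at most \(\omega_1\), and \(C_\alpha=C_\beta\cap\alpha\) whenever \(\alpha<\beta\) is a limit point of \(C_\beta\). We may assume that \(0\in C_\beta\). We also let \(C_0=\emptyset\) and \(C_{\alpha+1}=\{0,\alpha\}\).

By recursion on \(\beta\) we define \textit{weights} \(w_\beta:C_\beta\rightarrow\omega_1\) and ordinals \(\rho(\xi,\beta)<\omega_1\) for \(\xi\leq\beta\).
\begin{enumerate}
\item \(w_\beta(0)=0\) if \(\beta>0\).
\item If \(\sigma<\alpha\) are consecutive elements of \(C_\beta\), then
\[w_\beta(\alpha)=\max\{w_\beta(\sigma),\rho(\sigma,\alpha)\}+1.\]
\item If \(\alpha\in C_\beta\) is a limit point of \(C_\beta\), then \(w_\beta(\alpha)=\sup\{w_\beta(\xi):\xi\in C_\beta\cap\alpha\}\).
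\item \(\rho(\beta,\beta)=0\). If \(\xi<\beta\) and \(\alpha=\min(C_\beta\setminus\xi)\), then
\[\rho(\xi,\beta)=\max\{w_\beta(\alpha),\rho(\xi,\alpha)\}.\]
\end{enumerate}
The function \(w_\beta\) is strictly increasing and continuous. If \(\alpha<\beta\) is a limit point of \(C_\beta\), then \(w_\alpha=w_\beta\res\alpha\), and so \(\rho(\xi,\alpha)=\rho(\xi,\beta)\) for all \(\xi<\alpha\).

The \textit{walk} from \(\beta\) to \(\mu\leq\beta\) is the sequence \(\beta=\beta_0>\beta_1>\dots>\beta_k=\mu\) given by \(\beta_{i+1}=\min(C_{\beta_i}\setminus\mu)\). Its weights are the ordinals \(w_{\beta_i}(\beta_{i+1})\), and \(\rho(\mu,\beta)\) is the largest of them. For \(\eps<\omega_1\) let
\[F_\eps(\beta)=\{\xi\leq\beta:\rho(\xi,\beta)\leq\eps\}.\]
These sets increase with \(\eps\), and their union is \(\beta+1\).

Our \(\rho\) is a variant of \Todorcevic's \(\rho\)-function of a square sequence (see~\cite{Walks}, Chapter~7), and it has the same basic properties. As the definition is different, we prove them.

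\begin{lemma}\label{Rho}
Let \(\beta<\omega_2\) and \(\eps<\omega_1\).
\begin{enumerate}
\item If \(\alpha\in F_\eps(\beta)\), then \(F_\eps(\alpha)=F_\eps(\beta)\cap(\alpha+1)\).
\item \(F_\eps(\beta)\) is a countable closed set of ordinals containing \(0\) and \(\beta\).
\item If \(\mu\in F_\eps(\beta)\), then the walk from \(\beta\) to \(\mu\) lies in \(F_\eps(\beta)\) and all its weights are at most \(\eps\).
\item If \(\xi\in C_\beta\) and \(w_\beta(\xi)>\eps\), then \(F_\eps(\beta)\cap\beta\subseteq\xi\).
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (1) and (2) by induction on \(\beta\), the case \(\beta=0\) being trivial. Let \(K=\{\alpha\in C_\beta:w_\beta(\alpha)\leq\eps\}\).

We first verify (1) for \(\alpha\in K\), by induction on \(\alpha\). It is clear if \(\alpha=0\) or if \(\alpha\) is a limit point of \(C_\beta\). Otherwise let \(\sigma\) be the predecessor of \(\alpha\) in \(C_\beta\). The sets \(F_\eps(\alpha)\) and \(F_\eps(\beta)\) agree on \((\sigma,\alpha]\) by the definition of \(\rho\). Both meet \(\sigma+1\) in \(F_\eps(\sigma)\): the first because \(\rho(\sigma,\alpha)<w_\beta(\alpha)\leq\eps\), and the second because \(\sigma\in K\).

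Now let \(\alpha\in F_\eps(\beta)\cap\beta\) be arbitrary, and let \(\alpha'=\min(C_\beta\setminus\alpha)\). Then \(\alpha'\in K\) and \(\alpha\in F_\eps(\alpha')\), so
\[F_\eps(\alpha)=F_\eps(\alpha')\cap(\alpha+1)=F_\eps(\beta)\cap(\alpha+1).\]

This proves (1), and it shows that \(F_\eps(\beta)\cap\beta\) is the union of the sets \(F_\eps(\alpha)\), \(\alpha\in K\), which end-extend one another. Since \(w_\beta\) is strictly increasing and continuous, \(K\) is countable, and it either has a largest element or is cofinal in \(\beta\). This gives (2).

For (3), note that the walk from \(\beta\) to \(\beta_i\) is an initial segment of the walk from \(\beta\) to \(\mu\). For (4), note that the walk from \(\beta\) to any \(\zeta\in[\xi,\beta)\) begins with a weight at least \(w_\beta(\xi)\).
\end{proof}

Define \(\pi_\eps(\xi)=\otp(F_\eps(\xi)\cap\xi)\). By Lemma~\ref{Rho}(1), for every \(\beta\) the restriction of \(\pi_\eps\) to \(F_\eps(\beta)\) is the transitive collapse of that set. In particular it is strictly increasing.

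\section{Countably Many Trees}
We prove both halves of Theorem~\ref{Main} at once. The word \textit{small} will mean either ``finite'' throughout, or ``countable'' throughout.

Let \(\Sigma\) be the set of successor ordinals below \(\omega_2\). A \textit{vector} is a sequence \(x=\langle x(n):n<\omega\rangle\) of subsets of \(\Sigma\). We add sequences of sets by taking symmetric differences in each coordinate, so that \(x+x=0\). We write
\[\supp x=\bigcup_n x(n),\qquad x\res J=\langle x(n)\cap J:n<\omega\rangle.\]
The vector \(x\) is \textit{small} if every \(x(n)\) is small. If \(\supp x\subseteq F_\eps(\alpha)\), then \(\pi_\eps[x]\) is the sequence of the images of the sets \(x(n)\) under \(\pi_\eps\). On the vectors supported in \(F_\eps(\alpha)\), the map \(x\mapsto\pi_\eps[x]\) is injective and additive.

Using CH, let \(\langle r_j:j<\omega_1\rangle\) list all \(\omega\)-sequences of small subsets of \(\omega_1\). For \(\alpha<\omega_2\) and \(\eta,j<\omega_1\), define the vector \(x_{\alpha,\eta,j}\) by
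\[x_{\alpha,\eta,j}(n)=\{\xi\in F_\eta(\alpha)\cap\Sigma:\pi_\eta(\xi)\in r_j(n)\}.\]
Let \(G_\eps(\beta)\) be the group generated by the vectors \(x_{\alpha,\eta,j}\) with \(\alpha\in F_\eps(\beta)\) and \(\eta,j\leq\eps\).

\begin{lemma}\label{Groups}
Let \(\beta<\omega_2\).
\begin{enumerate}
\item \(G_\eps(\beta)\) is a countable group of small vectors supported in \(F_\eps(\beta)\), and it increases with \(\eps\).
\item Every small vector supported in \(\beta+1\) belongs to some \(G_\eps(\beta)\).
\item If \(\mu\in F_\eps(\beta)\), then \(G_\eps(\mu)\subseteq G_\eps(\beta)\). Moreover, \(x\res(\sigma,\mu]\in G_\eps(\mu)\) for all \(x\in G_\eps(\beta)\) and \(\sigma<\mu\).
\end{enumerate}
\end{lemma}
\begin{proof}
Clause (1) and the inclusion in (3) follow from Lemma~\ref{Rho}. A small vector \(x\) supported in \(\beta+1\) has countable support, so it is supported in some \(F_\eta(\beta)\). If \(r_j=\pi_\eta[x]\), then \(x=x_{\beta,\eta,j}\). This gives (2).

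For the rest of (3), let \(x_{\alpha,\eta,j}\) be a generator of \(G_\eps(\beta)\) and let \(\xi\leq\mu\). Since \(F_\eta(\alpha)\) is closed and contains \(0\), the set \(F_\eta(\alpha)\cap(\xi+1)\) has a largest element \(\alpha'\), and it is then equal to \(F_\eta(\alpha')\). Hence \(x_{\alpha,\eta,j}\res(\xi+1)=x_{\alpha',\eta,j}\). Also \(\alpha'\in F_\eps(\beta)\cap(\mu+1)=F_\eps(\mu)\). It follows that \(x\res(\xi+1)\in G_\eps(\mu)\) for every \(x\in G_\eps(\beta)\). Finally, \(x\res(\sigma,\mu]=x\res(\mu+1)+x\res(\sigma+1)\).
\end{proof}

A \textit{label} is a quadruple \(\ell=(\eps,\theta,a,H)\) in which \(\eps,\theta<\omega_1\), \(a\) is an \(\omega\)-sequence of subsets of \(\theta+1\), and \(H\) is a countable group of such sequences. We write \(H_\ell\) for its last entry. By CH there are only \(\omega_1\) labels. Fix a linear order \(\prec\) of the labels such that \((\eps,\theta,a,H)\prec(\eps',\theta',a',H')\) whenever \((\eps,\theta)\) is lexicographically smaller than \((\eps',\theta')\).

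By the Hewitt--Marczewski--Pondiczery theorem (\cite{Engelking}, 2.3.15), a product of at most \(2^\omega\) countable discrete spaces is separable. So we can fix functions \(g_n\in\prod_\ell H_\ell\), for \(n<\omega\), such that
\begin{equation}\label{Dense}
\text{every finite partial function } v \text{ with } v(\ell)\in H_\ell \text{ is contained in some } g_n.
\end{equation}

We now define vectors \(e_\beta\), supported in \(\beta\), by recursion on \(\beta<\omega_2\). Once \(e_\alpha\) is defined, we attach to each \(\eps<\omega_1\) the label
\[\ell(\eps,\alpha)=\bigl(\eps,\ \pi_\eps(\alpha),\ \pi_\eps[e_\alpha\res F_\eps(\alpha)],\ \{\pi_\eps[x]:x\in G_\eps(\alpha)\}\bigr).\]
If \(v\) is a function which assigns to \(\ell=\ell(\eps,\alpha)\) a value in \(H_\ell\), let \(m^v(\eps,\alpha)\) be the unique \(x\in G_\eps(\alpha)\) with \(\pi_\eps[x]=v(\ell)\). Let \(m(\eps,\alpha)\) be the diagonal vector given by
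\[m(\eps,\alpha)(n)=m^{g_n}(\eps,\alpha)(n).\]
It is small and supported in \(F_\eps(\alpha)\).

Every element of \(\Sigma\cap\beta\) lies in a unique interval \((\sigma,\alpha]\) whose endpoints are consecutive elements of \(C_\beta\). We define \(e_\beta\) by requiring that, on each such interval,
\begin{equation}\label{Recursion}
e_\beta\res(\sigma,\alpha]=\bigl(e_\alpha+m(w_\beta(\alpha),\alpha)\bigr)\res(\sigma,\alpha].
\end{equation}
If \(\alpha<\beta\) is a limit point of \(C_\beta\), then \(e_\beta\res(\alpha+1)=e_\alpha\) by the coherence of the square sequence.

Let \(\mu>0\). An equation between vectors \textit{holds near} \(\mu\) if, for some \(\sigma<\mu\), it holds after both sides are restricted to \((\sigma,\mu]\). We shall pass from local to global statements as follows. Suppose that \(\sigma(\mu)<\mu\) has been chosen for every \(\mu\in(0,\nu]\). Iterating \(\sigma\) from \(\nu\), we reach \(0\) after finitely many moves. Hence \((0,\nu]\) is the disjoint union of finitely many intervals of the form \((\sigma(\mu),\mu]\).

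Let \(\beta_0>\dots>\beta_k\) be the walk from \(\beta\) to \(\mu>0\). Its \textit{steps} are the pairs \((w_{\beta_i}(\beta_{i+1}),\beta_{i+1})\) for which \(\beta_{i+1}\) is not a limit point of \(C_{\beta_i}\). Note that if \(\beta_{i+1}\) is a limit point of \(C_{\beta_i}\), then \(\beta_{i+1}=\mu\). The weight of a step \((\eps,\alpha)\) is \(\eps\), and its label is \(\ell(\eps,\alpha)\).

\begin{lemma}\label{Germ}
If \(0<\mu\leq\beta\), then near \(\mu\) we have
\[e_\beta=e_\mu+\sum m(\eps,\alpha),\]
where the sum is over the steps \((\eps,\alpha)\) of the walk from \(\beta\) to \(\mu\). Consequently, \((e_\beta+e_\nu)\res(\nu+1)\) is small whenever \(\nu\leq\beta\).
\end{lemma}
\begin{proof}
We use induction on the length of the walk. There is nothing to prove if \(\mu=\beta\). If \(\beta_1\) is a limit point of \(C_\beta\), then \(\beta_1=\mu\) and \(e_\beta\res(\mu+1)=e_\mu\). Otherwise \(\beta_1\) has a predecessor \(\sigma\) in \(C_\beta\), and \(\sigma<\mu\leq\beta_1\). Now apply~\eqref{Recursion} and the induction hypothesis for \(\beta_1\).

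For the last statement, every \(\mu\in(0,\nu]\) has an interval \((\sigma(\mu),\mu]\) on which \(e_\beta+e_\nu\) is a finite sum of small vectors. Finitely many of these intervals cover \((0,\nu]\).
\end{proof}

For \(t\in 2^\alpha\), let \(\hat t=\{\xi+1:t(\xi)=1\}\). The map \(t\mapsto\hat t\) identifies \(2^\alpha\) with the power set of \(\Sigma\cap(\alpha+1)\). Define
\[T_n=\bigcup_{\alpha<\omega_2}\{t\in 2^\alpha:\hat t\sd e_\alpha(n)\text{ is small}\}.\]
By Lemma~\ref{Germ}, \(T_n\) is downward closed. Every node has two immediate successors and has extensions on all higher levels. By CH, the levels have cardinality at most \(\omega_1\). If small means finite, then \(T_n\) is uniformly coherent. If small means countable, then \(T_n\) is countably compact.

\section{Matching Two Sequences of Nodes}
In this section we show that the difference between \(e_\beta\) and \(e_\nu\) can be prescribed in one coordinate. We first single out the steps which matter in Lemma~\ref{Germ}.

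An ordinal \(\eps<\omega_1\) is \textit{large at} \(\mu>0\) if \(F_\eps(\mu)\cap\Sigma\) meets \((\sigma,\mu]\) for every \(\sigma<\mu\). A step \((\eps,\alpha)\) of a walk to \(\mu\) is \textit{active} if \(\mu\in F_\eps(\alpha)\) and \(\eps\) is large at \(\mu\).

If the step is not active, then \(F_\eps(\alpha)\cap\Sigma\) is disjoint from some interval \((\sigma,\mu]\). This follows from Lemma~\ref{Rho}(2) when \(\mu\notin F_\eps(\alpha)\), and from Lemma~\ref{Rho}(1) otherwise. So \(m(\eps,\alpha)=0\) near \(\mu\), and the sum in Lemma~\ref{Germ} may be taken over the active steps only.

\begin{lemma}\label{Active}
Consider the walk from \(\beta\) to \(\mu>0\).
\begin{enumerate}
\item The labels of the active steps are strictly \(\prec\)-decreasing along the walk.
\item If \(\eta\) is large at \(\mu\) and \(\eta<\rho(\mu,\beta)\), then there is an active step of weight \(\rho(\mu,\beta)\).
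\item If \((\eps,\alpha)\) is the first active step, then near \(\mu\) we have \(e_\beta=e_\alpha+m(\eps,\alpha)\), and near \(\mu\) the vector \(e_\alpha+e_\mu\) is supported in \(F_\eps(\mu)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that \((\eps,\alpha)\) is active and \((\eps',\alpha')\) is a later step. Since \(\mu\in F_\eps(\alpha)\), Lemma~\ref{Rho}(3) gives \(\eps'\leq\eps\) and \(\alpha'\in F_\eps(\alpha)\cap\alpha\). If \(\eps'=\eps\), then \(\pi_\eps(\alpha')<\pi_\eps(\alpha)\). This proves (1).

It also shows that \(m(\eps',\alpha')\) is supported in \(F_\eps(\alpha)\), and \(F_\eps(\alpha)\cap(\mu+1)=F_\eps(\mu)\). So (3) follows from Lemma~\ref{Germ}, applied to \(\beta\) and to \(\alpha\).

For (2), let \(\eps=\rho(\mu,\beta)\) and choose \(i\) with \(w_{\beta_i}(\beta_{i+1})=\eps\). The later weights are at most \(\eps\), so \(\mu\in F_\eps(\beta_{i+1})\). Also \(\eps\) is large at \(\mu\), because \(\eta\) is. It remains to see that \((\eps,\beta_{i+1})\) is a step. If it were not, then \(\mu=\beta_{i+1}\) would be a limit point of \(C_{\beta_i}\), and \(\eps\) would be the supremum of the values of \(w_\mu\). One of these values would exceed \(\eta\), so \(F_\eta(\mu)\cap\mu\) would be bounded in \(\mu\) by Lemma~\ref{Rho}(4). Since \(\mu\notin\Sigma\), this contradicts the assumption that \(\eta\) is large at \(\mu\).
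\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{Matching}
Let \(\nu\leq\beta<\omega_2\) and \(\delta<\omega_1\). Suppose that \(x\in G_\delta(\nu)\) and that \(\supp x\) is disjoint from \(F_\delta(\beta)\). Then there is \(n<\omega\) such that
\[e_\beta(n)\cap(\nu+1)=e_\nu(n)\sd x(n).\]
\end{lemma}
\begin{proof}
Let \(z=e_\beta+e_\nu+x\). We have to find \(n\) such that \(z(n)\cap(0,\nu]=\emptyset\).

Fix \(\mu\in(0,\nu]\) for the moment. Let \(A\) list the active steps of the walk from \(\beta\) to \(\mu\), and let \(B\) list those of the walk from \(\nu\) to \(\mu\). By an \textit{entry} we mean a term of one of these lists, so a step occurring in both lists gives two entries. By Lemma~\ref{Germ}, near \(\mu\) we have
\begin{equation}\label{Local}
z=x+\sum_{(\eps,\alpha)\in A}m(\eps,\alpha)+\sum_{(\eps,\alpha)\in B}m(\eps,\alpha).
\end{equation}

\medskip
\noindent\textit{Claim 1. Suppose that \(x\) does not vanish near \(\mu\). Then \(\mu\in F_\delta(\nu)\), every step in \(B\) has weight at most \(\delta\), and some step in \(A\) has weight greater than \(\delta\).}

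\smallskip
The support of \(x\) is contained in \(F_\delta(\nu)\cap\Sigma\) and meets every interval \((\sigma,\mu]\). Since \(F_\delta(\nu)\) is closed, \(\mu\in F_\delta(\nu)\), and \(\delta\) is large at \(\mu\). The statement about \(B\) follows from Lemma~\ref{Rho}(3). If \(\mu\) belonged to \(F_\delta(\beta)\), we would have
\[\supp x\cap(\mu+1)\subseteq F_\delta(\mu)\subseteq F_\delta(\beta),\]
and \(x\) would vanish on \(\mu+1\). So \(\rho(\mu,\beta)>\delta\), and Lemma~\ref{Active}(2) finishes the proof of the claim.

\medskip
Call an entry \textit{leading} if its label is strictly \(\prec\)-greater than the label of every other entry.

\medskip
\noindent\textit{Claim 2. If there is no leading entry, then \(z=0\) near \(\mu\).}

\smallskip
By Lemma~\ref{Active}(1), either both lists are empty, or both are nonempty and their first terms have the same label. In either case \(x=0\) near \(\mu\), by Claim~1. If both lists are empty, we are done by~\eqref{Local}.

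Otherwise the first terms have the form \((\eps,\alpha)\) and \((\eps,\alpha')\), with a common label \(\ell=(\eps,\theta,a,H)\). Both \(F_\eps(\alpha)\) and \(F_\eps(\alpha')\) meet \(\mu+1\) in \(F_\eps(\mu)\). For \(\xi\in F_\eps(\mu)\) and \(n<\omega\) we have
\begin{gather*}
\xi\in e_\alpha(n)\iff\pi_\eps(\xi)\in a(n)\iff\xi\in e_{\alpha'}(n),\\
\xi\in m(\eps,\alpha)(n)\iff\pi_\eps(\xi)\in g_n(\ell)(n)\iff\xi\in m(\eps,\alpha')(n).
\end{gather*}
Near \(\mu\) and outside \(F_\eps(\mu)\), the vectors \(m(\eps,\alpha)\) and \(m(\eps,\alpha')\) vanish, while \(e_\alpha\) and \(e_{\alpha'}\) both agree with \(e_\mu\) by Lemma~\ref{Active}(3). Hence, by the same lemma,
\[e_\beta=e_\alpha+m(\eps,\alpha)=e_{\alpha'}+m(\eps,\alpha')=e_\nu\]
near \(\mu\). This proves the claim.

\medskip
\noindent\textit{Claim 3. Suppose that \((\eps,\alpha)\) is a leading entry. Then \(\mu\in F_\eps(\nu)\), and for all sufficiently large \(\sigma<\mu\) the group \(G_\eps(\mu)\) contains}
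\begin{enumerate}
\item[(a)] \textit{the vector \(x\res(\sigma,\mu]\), and}
\item[(b)] \textit{the vector \(y\res(\sigma,\mu]\), for every entry \((\eps',\alpha')\) and every \(y\in G_{\eps'}(\alpha')\).}
\end{enumerate}

All entries have weight at most \(\eps\), and \(\eps\) is large at \(\mu\). If \(\rho(\mu,\nu)>\eps\), Lemma~\ref{Active}(2) would give a step in \(B\) of weight greater than \(\eps\). So \(\mu\in F_\eps(\nu)\).

Clause (a) is trivial if \(x\) vanishes near \(\mu\). Otherwise Claim~1 gives \(\mu\in F_\delta(\nu)\) and \(\delta<\eps\), so \(x\res(\sigma,\mu]\in G_\delta(\mu)\subseteq G_\eps(\mu)\) by Lemma~\ref{Groups}. In (b) we have \(\mu\in F_{\eps'}(\alpha')\), so \(y\res(\sigma,\mu]\in G_{\eps'}(\mu)\subseteq G_\eps(\mu)\) for the same reason. This proves the claim.

\medskip
Now we let \(\mu\) vary. For every \(\mu\in(0,\nu]\), choose \(\sigma(\mu)<\mu\) so large that~\eqref{Local} and the conclusion of Claim~2 or Claim~3, whichever applies, hold on \((\sigma(\mu),\mu]\). Partition \((0,\nu]\) into finitely many intervals \(J_i=(\sigma(\mu_i),\mu_i]\).

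Let \(I\) be the set of those \(i\) for which there is a leading entry at \(\mu_i\). The vector \(z\) vanishes on \(J_i\) for \(i\notin I\). For \(i\in I\), let \((\eps_i,\alpha_i)\) be the leading entry, let \(\ell_i\) be its label, and let \(O_i\) list the other entries at \(\mu_i\). Let \(D\) be the finite set of the labels of all entries at the points \(\mu_i\), \(i\in I\).

We define \(v(\ell)\in H_\ell\) for \(\ell\in D\) by recursion along \(\prec\). Let \(\ell\in D\), and let \(\eps\) be its first coordinate. For every \(i\in I\) with \(\ell_i=\ell\), the labels of the entries in \(O_i\) are \(\prec\)-smaller than \(\ell\). So the vector
\[u_i=\Bigl(x+\sum_{(\eps',\alpha')\in O_i}m^v(\eps',\alpha')\Bigr)\res J_i\]
is already defined. By Claim~3 and Lemma~\ref{Groups}(3), we have \(u_i\in G_\eps(\mu_i)\subseteq G_\eps(\alpha_i)\). Hence \(\pi_\eps[u_i]\in H_\ell\). Put
\[v(\ell)=\sum_{i\in I,\ \ell_i=\ell}\pi_\eps[u_i],\]
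an empty sum being \(0\).

We check that, for every \(i\in I\),
\begin{equation}\label{Solved}
m^v(\eps_i,\alpha_i)\res J_i=u_i.
\end{equation}
Write \(\eps=\eps_i\). Both sides are supported in \(J_i\cap F_\eps(\mu_i)\). Let \(\xi\) be a point of this set. It belongs to \(m^v(\eps,\alpha_i)(n)\) if and only if \(\pi_\eps(\xi)\in v(\ell_i)(n)\). By Claim~3, the point \(\xi\) and the supports of all the \(u_k\) with \(\ell_k=\ell_i\) lie in the single set \(F_\eps(\nu)\), on which \(\pi_\eps\) is injective. Moreover \(\supp u_k\subseteq J_k\), and the intervals \(J_k\) are disjoint. So \(\pi_\eps(\xi)\in v(\ell_i)(n)\) if and only if \(\xi\in u_i(n)\). This proves~\eqref{Solved}.

By~\eqref{Dense}, there is \(n\) such that \(v\subseteq g_n\). Then \(m(\eps,\alpha)(n)=m^v(\eps,\alpha)(n)\) whenever \(\ell(\eps,\alpha)\in D\). For \(i\in I\), equations~\eqref{Local} and~\eqref{Solved} now give
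\[z(n)\cap J_i=u_i(n)\sd\bigl(m^v(\eps_i,\alpha_i)(n)\cap J_i\bigr)=\emptyset.\]
Therefore \(z(n)\cap(0,\nu]=\emptyset\), as required.
\end{proof}

\section{One of the Trees Is Souslin}
It remains to reduce an arbitrary family of sequences of nodes to the situation of Lemma~\ref{Matching}.

\begin{lemma}\label{Comparable}
Let \(t^\gamma_n\in T_n\) for \(\gamma<\omega_2\) and \(n<\omega\). Then there are \(\gamma<\gamma'\) and \(n\) such that \(t^\gamma_n\) and \(t^{\gamma'}_n\) are comparable.
\end{lemma}
\begin{proof}
Two nodes which have comparable extensions are comparable. So we may assume that, for each \(\gamma\), all the nodes \(t^\gamma_n\) have the same height \(\nu_\gamma>\gamma\). Write
\[\langle\hat t^\gamma_n:n<\omega\rangle=e_{\nu_\gamma}+x^\gamma.\]
The vector \(x^\gamma\) is small and supported in \(\nu_\gamma+1\). By Lemma~\ref{Groups}(2), it belongs to \(G_{\delta_\gamma}(\nu_\gamma)\) for some \(\delta_\gamma<\omega_1\).

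If \(\cf\gamma=\omega_1\), the countable set \(F_{\delta_\gamma}(\nu_\gamma)\cap\gamma\) is bounded in \(\gamma\). By the pressing down lemma and CH, there are a stationary set \(S\) of ordinals of cofinality \(\omega_1\), an ordinal \(\delta\), a set \(R\) and a vector \(x^*\) such that, for all \(\gamma\in S\),
\[\delta_\gamma=\delta,\qquad F_\delta(\nu_\gamma)\cap\gamma=R,\qquad x^\gamma\res\gamma=x^*.\]

Choose \(\gamma<\gamma'\) in \(S\) with \(\nu_\gamma<\gamma'\). Let \(\nu=\nu_\gamma\), \(\beta=\nu_{\gamma'}\) and \(x=x^\gamma\res(\gamma,\nu]\). Then \(x\in G_\delta(\nu)\) by Lemma~\ref{Groups}(3). Its support is disjoint from \(F_\delta(\beta)\), because \(F_\delta(\beta)\cap(\nu+1)=R\subseteq\gamma\). Let \(n\) be given by Lemma~\ref{Matching}. Since \(x^\gamma=x^*+x\) and \(x^{\gamma'}\res(\nu+1)=x^*\), we get
\[\hat t^{\gamma'}_n\cap(\nu+1)=\bigl(e_\beta(n)\cap(\nu+1)\bigr)\sd x^*(n)=e_\nu(n)\sd x(n)\sd x^*(n)=\hat t^\gamma_n.\]
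Thus \(t^\gamma_n\subseteq t^{\gamma'}_n\).
\end{proof}

Suppose that every \(T_n\) had an antichain of cardinality \(\omega_2\), enumerated without repetitions as \(\langle t^\gamma_n:\gamma<\omega_2\rangle\). This would contradict Lemma~\ref{Comparable}. So some \(T_n\) has no such antichain. It has no chain of cardinality \(\omega_2\) either, since the nodes that split off from a cofinal branch would form an antichain of that cardinality. Hence this \(T_n\) is an \(\omega_2\)-Souslin tree. The two meanings of the word small give the two trees of Theorem~\ref{Main}, and Theorem~\ref{Mahlo} follows.

\section{Conclusion}
Ordered by reverse inclusion, a countably compact \(\omega_2\)-Souslin tree is a countably compact, well-met poset with the \(\omega_2\)-chain condition. No filter on it meets all of its levels. By Theorem~\ref{Main}, a forcing axiom which excludes such trees under CH must refute \(\Box_{\omega_1}\), whatever the value of \(2^{\omega_1}\). As with the super-Souslin trees of~\cite{SSforcing}, the obstruction cannot be removed without adding reals or collapsing \(\omega_2\).

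\begin{theorem}\label{Outer}
Assume CH and \(\Box_{\omega_1}\), and let \(\langle T_n:n<\omega\rangle\) be either of the two sequences constructed above. In every outer model with the same reals and the same \(\omega_2\), at least one \(T_n\) is an \(\omega_2\)-Souslin tree.
\end{theorem}
\begin{proof}
Such a model has the same \(\omega_1\) and satisfies CH. It also has the same small vectors, since each of them is supported in some \(\nu<\omega_2\) and is coded by a real through a ground model injection of \(\nu\) into \(\omega_1\). So Lemmas~\ref{Groups} and~\ref{Matching} remain true there, and the proof of Lemma~\ref{Comparable} can be carried out in the outer model.
\end{proof}

The construction also works at every double successor. For uncountable \(\kappa\), the existence of a Souslin tree below is due to Lambie-Hanson and Rinot~\cite{LHR}, and what we add is coherence. The classical construction of a coherent tree, due to \Velickovic~\cite{Velickovic}, uses a square sequence with a built-in diamond.

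\begin{theorem}\label{General}
If \(\kappa\) is an infinite cardinal, \(2^\kappa=\kappa^+\) and \(\Box_{\kappa^+}\) holds, then there is a uniformly coherent \(\kappa^{++}\)-Souslin tree.
\end{theorem}
\begin{proof}
Replace \(\omega,\omega_1,\omega_2\) by \(\kappa,\kappa^+,\kappa^{++}\), replace ``countable'' by ``of cardinality at most \(\kappa\)'', and let small mean finite. Vectors now have \(\kappa\) coordinates. The enumeration of the \(r_j\), the number of labels and the pressing down argument only require \((\kappa^+)^\kappa=\kappa^+\). Property~\eqref{Dense} holds with \(\kappa\) functions, because a product of at most \(2^\kappa\) discrete spaces of cardinality at most \(\kappa\) has a dense subset of cardinality at most \(\kappa\) (\cite{Engelking}, 2.3.15). Walks, and the partitions into intervals \((\sigma(\mu),\mu]\), are still finite. The rest of the proof is unchanged.
\end{proof}

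There is little room to weaken the square hypothesis by allowing several clubs at each ordinal: Susice~\cite{Susice} showed that \(\Box_{\omega_1,2}\) is consistent with all \(\omega_2\)-Aronszajn trees being special. On the other hand, we do not know whether \(\Box_{\omega_1}\) can be replaced by \(\Box(\omega_2)\) in Theorem~\ref{Main}. The bound on the order types is what makes the sets \(F_\eps(\beta)\) countable, and our proof depends on this. A positive answer would close the remaining gap between the Mahlo cardinal of Theorem~\ref{Mahlo} and the weakly compact cardinal of Theorem~\ref{LaverShelah}.

\begin{thebibliography}{99}

\bibitem{Baumgartner}
J.~E. Baumgartner, \textit{Iterated forcing}, in Surveys in Set Theory, London Math. Soc. Lecture Note Ser. 87, Cambridge University Press, 1983, pp.~1--59.

\bibitem{DJ}
K.~J. Devlin and H.~Johnsbr{\aa}ten, \textit{The Souslin Problem}, Lecture Notes in Math. 405, Springer, 1974.

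\bibitem{Engelking}
R.~Engelking, \textit{General Topology}, 2nd ed., Heldermann, 1989.

\bibitem{Gregory}
J.~Gregory, \textit{Higher Souslin trees and the generalized continuum hypothesis}, J. Symbolic Logic, 41 (1976), pp.~663--671.

\bibitem{Jensen}
R.~B. Jensen, \textit{The fine structure of the constructible hierarchy}, Ann. Math. Logic, 4 (1972), pp.~229--308.

\bibitem{LHR}
C.~Lambie-Hanson and A.~Rinot, \textit{A forcing axiom deciding the generalized Souslin hypothesis}, Canad. J. Math., 71 (2019), pp.~437--470.

\bibitem{LS}
R.~Laver and S.~Shelah, \textit{The \(\aleph_2\)-Souslin hypothesis}, Trans. Amer. Math. Soc., 264 (1981), pp.~411--417.

\bibitem{Rinot}
A.~Rinot, \textit{Higher Souslin trees and the GCH, revisited}, Adv. Math., 311 (2017), pp.~510--531.

\bibitem{ShelahMA}
S.~Shelah, \textit{A weak generalization of MA to higher cardinals}, Israel J. Math., 30 (1978), pp.~297--306.

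\bibitem{ShelahDiamonds}
S.~Shelah, \textit{Diamonds}, Proc. Amer. Math. Soc., 138 (2010), pp.~2151--2161.

\bibitem{SSforcing}
S.~Shelah and L.~Stanley, \textit{S-forcing, I. A ``black-box'' theorem for morasses, with applications to super-Souslin trees}, Israel J. Math., 43 (1982), pp.~185--224.

\bibitem{SSmartin}
S.~Shelah and L.~Stanley, \textit{Generalized Martin's axiom and Souslin's hypothesis for higher cardinals}, Israel J. Math., 43 (1982), pp.~225--236.

\bibitem{Susice}
J.~Susice, \textit{The special Aronszajn tree property at \(\kappa^+\) and \(\Box_{\kappa,2}\)}, preprint, 2019.

\bibitem{Walks}
S.~\Todorcevic, \textit{Walks on Ordinals and Their Characteristics}, Progress in Mathematics 263, Birkh\"auser, 2007.

\bibitem{TX}
S.~\Todorcevic{} and S.~Xiong, \textit{An inconsistent forcing axiom at \(\omega_2\)}, arXiv preprint, 2020.

\bibitem{Velickovic}
B.~\Velickovic, \textit{Jensen's \(\Box\) principles and the Nov\'ak number of partially ordered sets}, J. Symbolic Logic, 51 (1986), pp.~47--58.

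\end{thebibliography}
\end{document}
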